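\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\GG}{{\mathbb{G}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\fA}{{\mathfrak{A}}}
\newcommand{\fS}{{\mathfrak{S}}}
\newcommand{\tS}{{\tilde\fS}}
\newcommand{\bC}{{\mathbf{C}}}
\newcommand{\bG}{{\mathbf{G}}}
\newcommand{\bH}{{\mathbf{H}}}
\newcommand{\bK}{{\mathbf{K}}}
\newcommand{\bL}{{\mathbf{L}}}
\newcommand{\bS}{{\mathbf{S}}}
\newcommand{\bT}{{\mathbf{T}}}
\newcommand{\bU}{{\mathbf{U}}}
\newcommand{\bv}{{\mathbf{v}}}
\newcommand{\bw}{{\mathbf{w}}}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\IBr}{\operatorname{IBr}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Ht}{\operatorname{ht}}
\newcommand{\len}{\operatorname{len}}
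\newcommand{\rk}{\operatorname{rk}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\GU}{\operatorname{GU}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\RG}{{\mathrm{R}\Gamma}}
\newcommand{\op}{{\mathrm{op}}}
\let\vhi=\varphi
\let\eps=\varepsilon
\let\ka=\kappa
\let\La=\Lambda

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\begin{document}

\title[Bounding decomposition numbers]{The defect of a character bounds the decomposition numbers of its block}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the composition length of the reduction modulo $p$ of an
irreducible character $\chi$ of a finite group $G$ is bounded in terms of
$|G|_p/\chi(1)_p$ alone. The same quantity bounds the number of Brauer
characters and all decomposition numbers of the block of $\chi$, although it
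does not bound the order of a defect group $D$. We also show that the Cartan
invariants of any block are at most $|D|$ times a function of $p$ and the
sectional rank of $D$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$, and let $\chi$ be an irreducible complex character of a finite
group $G$. Its restriction to the $p$-regular elements decomposes as
$\chi^0=\sum_\vhi d_{\chi\vhi}\vhi$, and we call
$$\len(\chi)=\sum_{\vhi\in\IBr(G)}d_{\chi\vhi}$$
the \emph{length} of $\chi$. Two of the oldest theorems of modular
representation theory say that the length is small when the \emph{defect}
$d_\chi$, given by $p^{d_\chi}=|G|_p/\chi(1)_p$, is small. By Brauer and Nesbitt,
$\len(\chi)=1$ if $d_\chi=0$. By Brauer \cite{Br41}, $\len(\chi)<p$ if
$d_\chi=1$.
\medskip

Malle, Navarro and Sambale \cite{MNS} asked what comes next. They proposed
bounds for characters of defect two, and proved them for $p$-solvable groups
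and for several families of quasi-simple groups. For $p=2$ they derived them
from the Alperin--McKay conjecture, which is now a theorem at this prime
\cite{Ru}. They also found that the obvious guess for defect three is wrong.
They left open whether any bound holds in general, and whether the number
$l(B)$ of irreducible Brauer characters can be bounded for a block $B$
containing a character of defect two.

The difficulty is that, from defect two on, $d_\chi$ no longer controls the
order of a defect group. The groups $\SL_2(q)$ with $q$ odd show this for $p=2$.
So even Donovan's conjecture does not give a bound. Our main result answers
both questions, for all primes and all defects. We write $r(B)$ for the
sectional rank of a defect group of $B$.

\begin{thmA}
 There is an absolute constant $C$ with the following property. If a $p$-block
 $B$ of a finite group contains an irreducible character of defect $d$, then
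 \begin{enumerate}[\rm(1)]
  \item $\len(\psi)\le\exp(p^{Cd})$ for every $\psi\in\Irr(B)$,
  \item $l(B)\le\exp(p^{Cd})$, and
  \item $r(B)\le p^{Cd}$.
 \end{enumerate}
\end{thmA}

Thus, up to reordering and repetition of rows, only finitely many decomposition
matrices occur for blocks having a character with a given value of
$|G|_p/\chi(1)_p$. The shape of the bound in (2) cannot be improved. If the odd
prime $p$ divides $q-1$ exactly once and $n=p^{d-1}$, then the principal block
of $\GL_n(q)$ has a character of defect $d$, and $l(B)$ is the number of
partitions of $n$ (see \cite[\S5.2]{MNS}). So $\log l(B)$ grows like
$p^{(d-1)/2}$. We do not compute $C$, and we make no claim about the precise
numerical bounds proposed in \cite{MNS}.
\medskip

The proof of Theorem~A goes through bounds in which the order of a defect group
is replaced by its rank. Let $\Ht(\chi)$ denote the height of $\chi$.

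\begin{thmB}
 There is an absolute constant $C$ with the following property. Let $B$ be a
 $p$-block of a finite group with defect group $D$ of sectional rank at most
 $r\ge1$, and set $c=\exp((pr)^C)$. Then
 \begin{enumerate}[\rm(1)]
  \item $l(B)\le c$,
  \item $\len(\chi)\le c\cdot p^{\Ht(\chi)}$ for every $\chi\in\Irr(B)$, and
  \item the sum of the Cartan invariants of $B$ is at most $c\cdot|D|$.
 \end{enumerate}
\end{thmB}

In particular, the decomposition numbers of characters of height zero are
bounded in terms of $p$ and $r$. The factor $p^{\Ht(\chi)}$ is necessary, as
the Heisenberg groups over $\ZZ/p^a\ZZ$ show. Brauer asked whether Cartan
invariants are at most $|D|$ (see \cite[Problem~22]{Br63}), and Landrock
\cite{La73} gave a counterexample. By (3), Brauer's inequality does hold up to
a factor depending only on $p$ and $r$. Part~(1) is a weak form of the
conjecture $l(B)\le p^r$ of Malle and Robinson \cite{MR}.
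\medskip

Both theorems depend on the classification of finite simple groups, through the
following result. Define $\bar d_\chi$ by
$p^{\bar d_\chi}=|G:Z(G)|_p/\chi(1)_p$.

\begin{thmC}
 There is an absolute constant $C$ such that every $p$-block $b$ of a
 quasi-simple group satisfies:
 \begin{enumerate}[\rm(a)]
  \item if $r\ge\max\{1,r(b)\}$, then $l(b)$ and the lengths of all
   $\theta\in\Irr(b)$ are at most $\exp((pr)^C)$;
  \item $r(b)\le p^{C(\bar d_\theta+1)}$ for every $\theta\in\Irr(b)$.
 \end{enumerate}
\end{thmC}

The closest earlier work is the recent preprint \cite{OAI} on Donovan's
conjecture. It bounds the Cartan invariants, and so the decomposition numbers,
by a function of $|D|$. Theorems~A and~B each imply such a bound. The estimates
in \cite{OAI} depend on $|D|$ through the Brauer--Feit theorem and the Cartan
determinant, and we use none of its results.

Our treatment of groups of Lie type has the same two stages as that in
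\cite{OAI}. For bounded rank we build projective characters from
Deligne--Lusztig varieties. This is modelled on the tilting representations of
Eteve \cite{Et} and Zhu \cite{Zh}, but we give a direct proof, which is a
quantitative form of an argument of Bonnaf\'e--Rouquier \cite{BR03} and Dudas
\cite{Du}. For classical groups of large rank we exchange runners on an abacus,
following Scopes \cite{Sc} and Hiss--Kessar \cite{HK}. Instead of Morita
equivalences we only need idempotents that annihilate no simple module, and
this can be tested on a single ordinary character (Lemma~\ref{lem:full}). The
same test deals with spin blocks and with linear primes, for which the earlier
work is \cite{Ke} and \cite{GrH}. The reduction to quasi-simple groups is in
the spirit of D\"uvel \cite{Due}.

\section{Blocks and normal subgroups}   \label{sec:prel}

We use the notation of \cite{N}. Blocks are taken over a large enough complete
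discrete valuation ring $\cO$ with algebraically closed residue field $\FF$ of
characteristic~$p$. We extend $\len$ additively to all characters, and set
$$\mu(B)=\max\{l(B),\ \len(\chi)\mid\chi\in\Irr(B)\},\qquad
  c(B)=\sum_{\chi\in\Irr(B)}\len(\chi)^2 .$$
So $c(B)$ is the sum of the Cartan invariants of $B$. All implied constants are
absolute. When $p$ and an upper bound $r\ge1$ for the sectional rank are given,
a quantity is called \emph{bounded} if it is at most $\exp((pr)^{O(1)})$. A
product of $(pr)^{O(1)}$ bounded quantities is bounded.

If $N\unlhd G$ and $\chi\in\Irr(G)$ lies over $\theta\in\Irr(N)$, then
$\chi(1)/\theta(1)$ divides $|G:NZ(G)|$. Hence $d_\theta\le d_\chi$ and
$\bar d_\theta\le\bar d_\chi$. If $\bar d_\chi=0$, then the block $B$ of $\chi$
has a central defect group \cite[Thm.~9.13]{N}, and so $\mu(B)=1$.

Our first lemma is a variant of well-known estimates of Olsson and Landrock
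(see \cite{La81}).

\begin{lem}   \label{lem:count}
 Let $B$ be a block of $G$, and let $Z$ be the Sylow $p$-subgroup of $Z(G)$.
 \begin{enumerate}[\rm(a)]
  \item At most $p^{2d}$ characters in $\Irr(B)$ have defect $\le d$.
  \item If $\chi\in\Irr(B)$, then at most $p^{2\bar d_\chi}$ characters of
   height zero in $\Irr(B)$ have $Z$ in their kernel.
 \end{enumerate}
\end{lem}

\begin{proof}
Let $[\chi,\psi]^0=|G|^{-1}\sum\chi(x)\psi(x^{-1})$, where $x$ runs over the
$p$-regular elements. This number lies in $\ZZ[1/p]$. If $\chi,\psi\in\Irr(B)$
and $\psi$ has height zero, its $p$-adic valuation is $-d_\chi$
\cite[Lemma~3.20 and Thm.~3.24]{N}, so its absolute value is at least
$p^{-d_\chi}$. Now (a) follows from
$\sum_\chi([\chi,\psi]^0)^2=[\psi,\psi]^0\le1$.

For (b), identify the $p$-regular elements of $G$ and of $G/Z$. Let $\gamma$ be
the class function on $G/Z$ that agrees with $\chi$ on them and is zero
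elsewhere. Since $|\chi|$ is constant on cosets of $Z$, we have
$[\gamma,\gamma]=|Z|[\chi,\chi]^0\le1$. Each $\psi$ that we are counting
satisfies $|[\gamma,\psi]|=|Z|\cdot|[\chi,\psi]^0|\ge p^{-\bar d_\chi}$. Apply
Bessel's inequality.
\end{proof}

Next comes a form of Higman's trace argument. If $H\le G$ and $f\in\cO G$ is an
idempotent commuting with $H$, then for each character $\xi$ of $G$ the function
$\xi_f(h)=\xi(hf)$ is a character of $H$, or zero.

\begin{lem}   \label{lem:full}
 Suppose that $|G:H|\chi(f)/\chi(1)$ is a unit of $\cO$ for one
 $\chi\in\Irr(B)$. Then $\len(\xi)\le\len(\xi_f)$ for all $\xi\in\Irr(B)$.
\end{lem}

\begin{proof}
The central character of $\chi$ takes the value $|G:H|\chi(f)/\chi(1)$ on
$z=\sum_{g\in G/H}gfg^{-1}$. Hence $z$ acts as a non-zero scalar on every simple
$\FF G$-module $S$ in $B$, and therefore $fS\ne0$. Multiplication by $f$ is
exact and commutes with reduction modulo~$p$.
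\end{proof}

The hypothesis says that $|G|/\chi(1)$ and $|H|/\chi_f(1)$ have the same
$p$-part.

\begin{lem}   \label{lem:normal}
 Let $N\unlhd G$, and let $B$ be a block of $G$ with $r(B)\le r$ covering the
 block $b$ of $N$. Let $\chi\in\Irr(B)$ lie over $\theta\in\Irr(b)$.
 \begin{enumerate}[\rm(a)]
  \item Set $n=|G:N|$. Then $l(B)/l(b)$ and $\len(\chi)/\len(\theta)$ lie
   between $1/n$ and $n$, and $c(B)\le n^3c(b)$.
  \item If $G/N$ is a $p'$-group, the same holds with $n=p^{2r^2}$.
  \item If $G/N$ is abelian, then $\mu(B)$ and $\mu(b)$ differ by a factor of
   at most $p^{2r^2}|G:NZ(G)|_p$.
  \item If $G/N$ is a $p$-group and $b$ is $G$-invariant, then $l(B)\le l(b)$,
   $$\len(\chi)\le p^{\Ht(\chi)-\Ht(\theta)}\len(\theta),\qquad
     c(B)\le|G:N|\,c(b),\qquad |G:N|\le p^{2d_\chi}.$$
 \end{enumerate}
\end{lem}

\begin{proof}
(a)~~An irreducible ordinary or Brauer character of $G$ restricts to a sum of at
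most $n$ conjugate irreducible ones, and one of $N$ lies under at most $n$ of
$G$. Every irreducible character of $b$ lies under one of $B$, and every one of
$B$ lies over one of $b$. The assertions follow.
\smallskip

(b)~~By the Fong--Reynolds theorem we may assume that $b$ is $G$-invariant. Let
$G[b]\unlhd G$ be Dade's group of elements that act on the algebra $b$ as inner
automorphisms. Since $G/N$ is a $p'$-group, each block of $G[b]$ covering $b$ is
the tensor product of $b$ with a full matrix algebra \cite[Thm.~7]{Ku}. By (a)
it is enough to show that $|G:G[b]|\le p^{2r^2}$.

Let $(Q,b_Q)$ be a maximal $b$-Brauer pair, and let $X$ be the stabiliser of
$b_Q$ in $C_G(Q)$. By Dade's theorem (\cite[Cor.~12.6]{Da}, see
\cite[Thm.~3.13]{Mu}) we have $G[b]=NX_0$, where $X_0$ is the kernel in $X$ of a
bilinear map
$$N_N(Q,b_Q)/C_N(Q)\times X\longrightarrow\FF^\times.$$
Also $G=NN_G(Q,b_Q)$ by the Frattini argument. So $|G:NX|$ and $|X:X_0|$ both
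divide $|\Aut(Q)|_{p'}$, which divides $|\GL_r(p)|$.
\smallskip

(c)~~If $G=NZ(G)$, then restriction preserves irreducibility and is a bijection
$\IBr(B)\to\IBr(b)$, so $\mu(B)=\mu(b)$. In general, apply (a) to the Sylow
$p$-subgroup of $G/NZ(G)$ and (b) to the remaining quotient.
\smallskip

(d)~~By Green's theorem, each irreducible Brauer character of $N$ lies under
exactly one of $G$, so $l(B)\le l(b)$. Write
$\chi_N=e(\theta_1+\cdots+\theta_t)$. Then $\len(\chi)\le et\len(\theta)$. A
defect group of $B$ maps onto $G/N$, so $et=p^{\Ht(\chi)-\Ht(\theta)}$. The sum
of the numbers $e^2$ over all $\chi$ above $\theta$ is $|G:N|/t$. This gives the
bound for $c(B)$, and also
$$p^{d_\chi-d_\theta}=|G:N|/et\ge(|G:N|/t)^{1/2}.$$
Finally $t\le p^{2d_\theta}$ by Lemma~\ref{lem:count}(a).
\end{proof}

\section{Proof of Theorems A and B}   \label{sec:red}

In this section we assume Theorem~C. A Morita equivalence over $\cO$ preserves
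decomposition matrices and defects of characters. So we may use the following
standard reduction.

\begin{lem}   \label{lem:reduced}
 Every block is Morita equivalent over $\cO$ to a block $B$, with isomorphic
 defect groups, of a group $G$ such that:
 \begin{enumerate}[\rm(1)]
  \item every block of a normal subgroup covered by $B$ is $G$-invariant;
  \item $Z=O_{p'}(G)$ is central;
  \item the blocks $b_1,\ldots,b_t$ of the components $L_1,\ldots,L_t$ of $G$
   that lie under $B$ have non-central defect groups.
 \end{enumerate}
 Set $P=O_p(G)$, $E=L_1\cdots L_t$ and $|P/\Phi(P)|=p^u$. Then there are normal
 subgroups
 $$EZ=N_0\le N_1\le\cdots\le N_7\le G$$
 such that each $N_{j+1}/N_j$ is a $p$-group or a $p'$-group, and $G/N_7$
 embeds into $\GL_u(p)\times\fS_t$.
\end{lem}

\begin{proof}
Among the blocks in question choose $B$ so that $|G:Z|$ is minimal, where
$Z=O_{p'}(Z(G))$. Then (1) holds by the Fong--Reynolds theorem. Suppose that
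$Z\le N\unlhd G$ and that $B$ covers a nilpotent block of $N$ with defect group
$Q$. By K\"ulshammer--Puig \cite{KP}, $B$ is Morita equivalent to a block, with
isomorphic defect groups, of a central $p'$-extension of a group of order
$|G:N||Q|$. Minimality forces $N=Q\times Z$. We get (2) by taking $N=O_{p'}(G)$.
If $b_i$ had a central defect group, then the product of $Z$ with the conjugates
of $L_i$ would be a non-solvable such $N$. This gives (3).

Let $N_1=F^*(G)=EZP$, and let $N_7$ be the kernel of the action of $G$ on
$P/\Phi(P)$ and on the set of components. A $p'$-element of $C_{N_7}(E)$
centralises $F^*(G)$, so it lies in $Z$. Hence $C_{N_7}(E)=Z\times P$, and
$N_7/N_1$ embeds into $\prod_i\Out(L_i/Z(L_i))$. By the classification this
group has derived length at most~3. Split each factor of the derived series of
$N_7/N_1$ into its $p$-part and its $p'$-part.
\end{proof}

Let $D$ be a defect group of $B$, and let $B_j$ be the block of $N_j$ covered by
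$B$. It has defect group $D\cap N_j$. Since $N_0$ is a central product,
$D\cap N_0$ is a product of defect groups of the $b_i$, and
\begin{equation}   \label{eq:base}
 \mu(B_0)\le\mu(b_1)\cdots\mu(b_t).
\end{equation}

\begin{proof}[Proof of Theorem B]
We have $u\le r$ because $P\le D$. By Lemma~\ref{lem:reduced}(3) the image of
$D\cap E$ in $E/Z(E)$ is a direct product of $t$ non-trivial groups, so
$t\le r$. Thus $|G:N_7|$ is bounded. By (\ref{eq:base}) and Theorem~C(a), so is
$\mu(B_0)$.

Now go up the series, using Lemma~\ref{lem:normal}(d) for the $p$-factors, (b)
for the $p'$-factors, and (a) for $G/N_7$. Heights do not change across a
$p'$-factor. If $\chi\in\Irr(B)$ lies over $\theta\in\Irr(B_7)$, then
$p^{\Ht(\theta)}\le|G:N_7|\,p^{\Ht(\chi)}$. This proves (1) and (2), for all
blocks.

By Brauer's formula, $|\Irr(B_0)|=\sum l(b_x)$, where $(x,b_x)$ runs over the
classes of $B_0$-subsections. There are at most $|D\cap N_0|$ of these, and
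$r(b_x)\le r$. So (1) shows that $c(B_0)/|D\cap N_0|$ is bounded. Across a
$p$-factor the order of the defect group is multiplied by $|N_{j+1}:N_j|$. Hence
(3) follows by going up the series once more.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $\chi\in\Irr(B)$ have defect $d$. We may assume that $d\ge1$. All irreducible
characters of subnormal subgroups below $\chi$ have defect at most $d$. By
Lemma~\ref{lem:normal}(d), $P$ and all $p$-factors $N_{j+1}/N_j$ have order at
most $p^{2d}$. In particular $u\le2d$.

Let $\theta\in\Irr(E)$ lie under $\chi$ and over $\theta_i\in\Irr(b_i)$. Then
$\sum_i\bar d_{\theta_i}=\bar d_\theta\le d$, and each summand is positive by
Lemma~\ref{lem:reduced}(3). So $t\le d$. Sectional rank is subadditive in
extensions, and therefore Theorem~C(b) gives
$$r(B)\le\sum_i r(b_i)+14d+u^2+t\le p^{O(d)}.$$
This is (3), and (2) now follows from Theorem~B(1). For (1), take
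$r=p^{O(d)}$. Then $\mu(B_0)$, $|G:N_7|$ and the orders of the $p$-factors are
bounded. By Lemma~\ref{lem:normal}(a) and (b), so is $\mu(B)$.
\end{proof}

\section{Symmetric, alternating and sporadic groups}   \label{sec:sym}

We begin the proof of Theorem~C. Call a family of blocks \emph{good} if its
members satisfy (a) and (b) of that theorem with a common constant $C$.

The Schur multiplier of a simple group is generated by two elements. So a block
$b$ of a quasi-simple group inflates into a block $\hat b$ of any larger
covering group, with $r(b)\le r(\hat b)\le r(b)+2$ and $\mu(b)\le\mu(\hat b)$.
Inflation does not change $\bar d$. Moreover, we may ignore finitely many groups
by enlarging $C$. This disposes of the covers of the sporadic groups, of the
Tits group, and of the simple groups with an exceptional multiplier. There
remain the groups $2.\fA_n$ with $n\ge8$, and the simply connected groups of Lie
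type.

We shall use several times that
\begin{equation}   \label{eq:mac}
 \fS_w\text{ has more than }w/p\text{ irreducible characters of }p'\text{-degree}.
\end{equation}
Indeed, by Macdonald's formula (see \cite{Ol}) their number is at least the
largest power of $p$ not exceeding $w$.

\begin{prop}   \label{prop:sym}
 The blocks of the groups $2.\fA_n$, $n\ge8$, are good.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:normal}(a) it suffices to treat a block $B$ of a double cover
$G=\tS_n$. We use the description of these blocks in \cite{Ol} and \cite{Ca}.
Either $B$ contains exactly one block of $\fS_n$, labelled by a $p$-core $\ka$
and a weight $w$, or $p$ is odd and $B$ is a spin block, labelled by a
$\bar p$-core $\ka$ and a weight $w$. A Sylow $p$-subgroup of $\tS_{pw}$ is a
defect group. So we may assume that $w\ge1$, and then $w\le r(B)\le2w+1$.
Counting labels gives $l(B)\le2(2p)^w$.

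In the first case, take the partitions in $B$ whose $p$-quotient is concentrated
in one fixed component and labels a character of $\fS_w$ of $p'$-degree. By the
hook formula they give characters of height zero. Thus
$w<p^{2\bar d_\chi+1}$ for all $\chi\in\Irr(B)$, by (\ref{eq:mac}) and
Lemma~\ref{lem:count}(b). In the second case the bar formula gives
$w\le d_\chi=\bar d_\chi$. This proves (b).

Set $m=n-pw$, and let $H$ be the preimage of $\fS_m\times\fS_{pw}$ in $G$. Let
$f$ be the sum of the block idempotents of $\tS_m$ belonging to the one or two
characters labelled by $\ka$. It commutes with $H$, and these blocks have
central defect groups. Let $\chi\in\Irr(B)$ be labelled by
$(\ka_1+pw,\ka_2,\ldots)$. There is just one way to get from this label to $\ka$
by removing nodes. By the branching rules (see \cite[Thm.~10.2]{HH}) we have
$\chi(f)=2^a\ka(1)$, where $a=0$ in the first case. The hook lengths,
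respectively bar lengths, of the label that are divisible by $p$ are
$p,2p,\ldots,wp$. So $n!/\chi(1)$ has the same $p$-part as $(pw)!$, while
$m!/\ka(1)$ is prime to $p$. Hence Lemma~\ref{lem:full} applies.

Let $\xi\in\Irr(B)$. The constituents of the restriction of $\xi_f$ to $\tS_m$
have length~1 and carry a single label. (For $p=2$ the block $f$ contains just
one spin character.) By the branching rules there are at most $2^{pw}(pw)!$ of
them, counted with multiplicity. So $\len(\xi)\le2^{pw}(pw)!$, which proves~(a).
\end{proof}

\section{Groups of Lie type}   \label{sec:lie}

Let $H=\bH^F$, where $\bH$ is simple and simply connected and $F$ is a Steinberg
endomorphism. Let $q$ be the absolute value of the eigenvalues of $F$ on the
character group of a maximal torus. Throughout, a plain letter denotes the group
of $F$-fixed points of the corresponding algebraic group.

\subsection{Defining characteristic}

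\begin{prop}   \label{prop:defchar}
 The blocks of the groups $H$ in their defining characteristic are good.
\end{prop}

\begin{proof}
Let $n$ be the rank of $\bH$, so that $|H|\le q^{4n^2}$. A block $b$ of positive
defect has full defect \cite{Hu}. A Sylow $p$-subgroup has an elementary abelian
quotient of order $q^n$, coming from the simple roots. So $q^n\le p^r$. As
$q^2\ge p$ we get $n\le2r$ and $|H|\le p^{8r^2}$, which gives (a).

It is shown in \cite[\S5.1]{MNS} that $q^n\le|H|_p/\theta(1)_p$ for every
$\theta\in\Irr(H)$ other than the Steinberg character. Since $Z(H)$ is a
$p'$-group, the same computation gives $r(b)\le\log_p|H|\le8\bar d_\theta^{\,2}$.
\end{proof}

\subsection{Non-defining characteristic: bounded rank}

From now on $p$ is different from the defining characteristic. The bounds in the
next theorem depend neither on $p$ nor on $q$.

\begin{thm}   \label{thm:rank}
 Let $\bG$ be connected reductive of rank $n$, with simple and simply connected
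 derived subgroup. Let $F$ be a Frobenius endomorphism, or any Steinberg
 endomorphism if $\bG$ is simple. Then every $p$-block $b$ of $G$ satisfies
 $r(b)\le3n$ and $\mu(b)\le\exp(O(n^4))$.
\end{thm}

\begin{proof}
Let $W$ be the Weyl group and $\nu\le2n^2$ the number of positive roots, so that
$|W|\le2^\nu$. A Sylow $p$-subgroup of $G$ normalises a maximal torus (see
\cite[\S25]{MT}), and $|W|_p\le p^{2n}$. So $r(b)\le3n$. If $q$ is less than
twice the Coxeter number, then $|G|\le\exp(O(n^3))$. We may therefore assume
that it is not.

Let $\bT\bU$ be an $F$-stable Borel subgroup, with $\bT$ an $F$-stable maximal
torus. For a word $\bw=(s_1,\ldots,s_m)$ in the simple reflections, let
$$Y(\bw)=\{(g_0\bU,\ldots,g_m\bU)\mid g_{i-1}^{-1}g_i\in\bU\dot s_i\bU,\
  g_m\bU=F(g_0)\bU\}.$$
This is a smooth variety of dimension $m$. It has commuting actions of $G$ and
$T_\bw=\bT^{s_1\cdots s_mF}$. The second action is free, with quotient $X(\bw)$.
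As a $G$-variety, $Y(\bw)$ does not depend on the representatives $\dot s_i$ and
is unchanged by braid moves. For a reduced word of $x\in W$ we write $Y(x)$. This
variety is affine, by our assumption on $q$ and \cite[Thm.~9.7 and \S11]{DL}.

Stabilisers in $G$ of points of $Y(\bw)$ are unipotent. So $\RG_c(Y(\bw),\FF)$
and its Poincar\'e dual $\RG(Y(\bw),\FF)$ are perfect complexes of
$\FF G$-modules \cite[Prop.~3.5]{DL}. Since $\FF G$ is self-injective, each is
represented by a complex of projective modules placed in the interval of degrees
spanned by its cohomology. Fix a simple $\FF G$-module $S$ and set
$$h^i_\bw=\dim\Ext^i_{\FF G}(S,\RG_c(Y(\bw),\FF)),\qquad
  h_\bw=\sum_{i=0}^{2m}h^i_\bw .$$
Then $\sum_i(-1)^ih^i_x$ is the coefficient of the projective indecomposable
character $\Phi_S$ in the virtual projective character
$R_x=\sum_{\theta\in\Irr(T_x)}R_{T_x}^G(\theta)$.
\smallskip

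(1)~~\emph{For every word $\bw$ of length $m$ we have
$h_\bw\le3^m\sum_{\ell(y)\le m}h_y$.}

This is clear if $\bw$ is reduced. Otherwise we may assume, after braid moves,
that $s_i=s_{i+1}$ is the reflection in a simple root $\alpha$. Let $\bv$ and
$\bv'$ be obtained by deleting one and both of these letters. A computation in
$\SL_2$ splits $Y(\bw)$ into two $G$-stable pieces. The closed piece, where
$g_{i-1}^{-1}g_{i+1}\in\bT\bU$, is an affine line bundle over $Y(\bv')$. On the
open piece, $g_i\bU$ is determined by its neighbours, and the only condition on
these is that $g_{i-1}^{-1}g_{i+1}\in\bU\dot s_i\alpha^\vee(z)\bU$ for some
$z\in\GG_m$.

The open piece is thus a family over $\GG_m$ with fibre $Y(\bv)$. Right
translations by $\bT$ trivialise it over the pull-back $V\to\GG_m$ of a Lang
isogeny of $\bT$. So it is isomorphic to $(V\times Y(\bv))/A$, where
$A\cong T_\bv$ is the group of the tame cover $V\to\GG_m$. A tame local system
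of rank one on $\GG_m$ has compactly supported cohomology only in degrees 1
and~2, of dimension at most one in each. Hence $\RG_c(V,\FF)$ is represented by a
complex with two terms, both direct summands of $\FF A$. By the K\"unneth
formula, $h_\bw\le h_{\bv'}+2h_\bv$. Now use induction on $m$.
\smallskip

(2)~~\emph{There is an integer $K_0=2^{O(n^2)}$ such that, for all $x\in W$,}
$$\sum_{i\ne\ell(x)}h^i_x\le K_0\sum_{\ell(y)<\ell(x)}h_y .$$

Let $\bw$ be a reduced word for $x$, of length $m$, and write $Y=Y(\bw)$. Let
$\Delta$ be the cone of $\RG_c(Y,\FF)\to\RG(Y,\FF)$. As $Y$ is smooth and affine,
the first complex lives in degrees $\ge m$ and the second in degrees $\le m$.
So $h_x^i=0$ for $i<m$, and $h^i_x\le\dim\Ext^{i-1}(S,\Delta)$ for $i>m$.

The variety $X(\bw)$ has a smooth compactification whose boundary is a divisor
with normal crossings. The boundary strata are the $X(\bv)$, for $\bv$ a proper
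subword of $\bw$ \cite[Lemma~9.11]{DL}. Let $j:Y\to\bar Y$ be the inclusion into
the normalisation of this compactification in $Y$. By the main theorem of
\cite{BR09}, the part of $\bar Y$ above $X(\bv)$ is $Y(\bv)/A_\bv$ for a subgroup
$A_\bv\le T_\bv$.

Let $X(\bv)$ have codimension $c$. The cover $Y\to X(\bw)$ is tame and abelian,
and its local monodromy is constant along $X(\bv)$ \cite[Lemma~9.13]{DL}. So the
restriction of $R^aj_*\FF$ to $Y(\bv)/A_\bv$ is the constant equivariant sheaf
$H^a(I,\FF)$, where $I$ is the kernel of the local monodromy. This is a subgroup
of finite index in the tame inertia group, which has rank $c$. So the sheaf has
rank $\binom ca$.

It follows that $\Delta$ is an iterated extension of at most $3^m$ complexes
$$\RG_c(Y(\bv)/A_\bv,\FF)[-a]\cong\RG\bigl(A_\bv,\RG_c(Y(\bv),\FF)\bigr)[-a]
  \qquad(a\ge0).$$
The group $A_\bv$ is abelian and generated by $n$ elements. Hence
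$\dim H^i(A_\bv,M)\le2^{n+i}\dim M$ for every $\FF A_\bv$-module $M$. In each
degree $\le2m$, the complex displayed therefore contributes at most
$2^{n+2m}h_\bv$ to $\Ext^*(S,\Delta)$. Since $\bv$ is shorter than $\bw$ and
$m\le\nu$, the claim follows from (1).
\smallskip

(3)~~Set $K=2K_0|W|+1$ and
$$\Psi=\sum_{x\in W}(-1)^{\ell(x)}K^{\nu-\ell(x)}R_x .$$
By (2), the coefficient of $\Phi_S$ in $(-1)^{\ell(x)}R_x$ is at least
$h_x-2K_0\sum_{\ell(y)<\ell(x)}h_y$. So its coefficient in $\Psi$ is at least
$\sum_yK^{\nu-\ell(y)-1}h_y$. The regular character is a linear combination of
the $R_x$ \cite[Prop.~7.5]{DL}, so some $h_y$ is non-zero. Therefore $\Psi$ is a
projective character in which every $\Phi_S$ occurs.

Let $\chi\in\Irr(G)$. For given $x$ it occurs in $R_{T_x}^G(\theta)$ for at most
$|W|$ characters $\theta$, each time with multiplicity at most $|W|^{1/2}$ in
absolute value. Hence
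$$\len(\chi)=\sum_S[\Phi_S,\chi]\le[\Psi,\chi]\le|W|^3K^\nu\le\exp(O(n^4)).$$

Finally, $b$ lies in a union of blocks $\cE_p(G,s)$, with $s\in G^*$ a semisimple
$p'$-element \cite[Thm.~9.12]{CE04}. Each $\Phi_S$ in $b$ has non-zero scalar
product with some $R_T^G(\theta)$. As $\Phi_S$ vanishes on $p$-singular
elements, we may replace $\theta$ by its $p'$-part. So $\Phi_S$ has a constituent
in the Lusztig series $\cE(G,s)$. This series has at most $|W|^2$ members, and
the bound for $l(b)$ follows from the bound for their lengths.
\end{proof}

\subsection{Non-defining characteristic: isolated blocks of classical groups}
\label{ssec:iso}

In this subsection $p$ is odd. We let $G=G_n$ be $\GL_n(\eps q)$ with
$\eps=\pm1$ and $p\nmid q-\eps$, where $\GL_n(-q)=\GU_n(q)$, or one of the
following groups, with $n\ge2$. In type $C_n$ we take the conformal symplectic
group, and in type $B_n$ the special Clifford group. In type $D_n$ we take the
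group whose character lattice has basis $e_1,\ldots,e_{n-1},x_1,x_2,y_1,y_2$,
with simple roots and coroots
\begin{gather*}
 e_i-e_{i+1}\ (i\le n-2),\qquad e_{n-1}+x_1,\qquad e_{n-1}+x_2,\\
 e_i^*-e_{i+1}^*,\qquad e_{n-1}^*+x_1^*-x_2^*+y_1^*,\qquad
 e_{n-1}^*-x_1^*+x_2^*+y_2^*.
\end{gather*}
Here $F$ is split, or twisted by $x_1\leftrightarrow x_2$,
$y_1\leftrightarrow y_2$.

In every case the derived subgroup is simply connected, the centre is connected
of dimension at most 3, and $|Z(G_n)|$ does not depend on $n$. Moreover, $G_n$
has split Levi subgroups $\GL_m(q)\times G_{n-m}$, respectively
$\GL_m(q^2)\times G_{n-2m}$ for unitary groups, whenever the second index is at
least~2.

Let $s\in G^*$ be an isolated semisimple $p'$-element, with $s=1$ in type $A$,
and set $\bC=C_{\bG^*}(s)$. This group is connected. In types $B$, $C$, $D$ its
root system is a union of at most two systems of these types, on complementary
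sets of the standard coordinates. We call the $F$-orbits on these systems the
\emph{factors} of $C$. A factor is a group of type $B$, $C$, $D$ or ${}^2D$ over
$\FF_Q$, where $Q=q^\delta$ and $\delta\le2$ is the length of the orbit. In type
$A$ the only factor is $C$ itself, and we set $Q=q^\delta$ with $\delta=1$ for
$\GL_n(q)$ and $\delta=2$ for $\GU_n(q)$.

Consider a split Levi subgroup of type $\GL_k(Q)\times X$ in a factor. The
$F$-fixed cocharacter defining it also defines a split Levi subgroup of $\bG^*$.
Provided that $n-\delta k\ge2$, the dual Levi subgroup is
\begin{equation}   \label{eq:levi}
 M=A\times G_{n-\delta k},\qquad\text{with }s=(\sigma,s')\in M^* .
\end{equation}
Here $A=\GL_k(Q)$ in type $A$ and $A=\GL_{\delta k}(q)$ otherwise. The
centraliser of $\sigma$ is $\GL_k(Q)$, and that of $s'$ has $X$ in place of the
given factor.
\medskip

We recall the labels of the unipotent characters of a factor (see
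\cite[Ch.~4]{GM}). A \emph{$\beta$-set} is a subset of $\ZZ$ that contains all
very negative and no very large integers. Its elements are \emph{beads} and the
other positions are \emph{gaps}. In type $A$ a label is the $\beta$-set of a
partition. It has one \emph{row} for $\GL_n(q)$, and two rows, the even and the
odd positions, for $\GU_n(q)$. In the other types a label is an ordered symbol,
that is, an ordered pair of $\beta$-sets, which are its rows.

Exchanging the rows of a symbol $\La$ gives $\La^\op$, which labels the same
character. For partitions we set $\La^\op=\La$. We write $\chi_\La$ for the
character with label $\La$. If a symbol of positive rank has $\La=\La^\op$, then
$\chi_\La$ denotes the sum of the two characters with this label; they have the
same degree. Labels are defined up to translation, and we choose representatives
that arise from each other by moving finitely many beads. Each row displays a
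partition. \emph{Lowering} a bead to the preceding position of its row removes
a node from it.

In type $A$ let $e\ge2$ be the order of $\eps q$ modulo $p$, and otherwise let
$e$ be the order of $Q^2$ modulo $p$. We are in the \emph{unitary case} if
$G=\GU_n(q)$ and $e$ is odd, or if $G$ is not of type $A$ and $p\mid Q^e+1$.
Otherwise we are in the \emph{linear case}. A \emph{runner} is a chain of
positions $\ldots,x-e,x,x+e,\ldots$. For symbols it stays in one row in the
linear case, and alternates between the rows in the unitary case. Sliding all
beads down their runners turns a label into its \emph{core}, and the number of
steps is its \emph{weight}. There are fewer than $2p$ runners, so at most
$(2p)^w$ labels have a given core and weight $w$.

If $C$ has two factors, then labels and cores are pairs, and $w$ denotes the sum
of the two weights $w_j$. We need the following known results.

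\begin{enumerate}[(F1)]
 \item Jordan decomposition identifies $\cE(G,s)$ with the set of unipotent
  characters of $C$. It preserves defects, and commutes up to sign with Lusztig
  induction (\cite{FS}, \cite[Thm.~4.7.2]{GM}). We use it to regard $\chi_\La$
  as a character of $G$. The series $\cE(G,s)$ is a basic set for $\cE_p(G,s)$
  \cite{GH}.
 \item Let $p^z=|Z(G)|_p$ and $p^a=(Q^{2e}-1)_p$. By the hook formula, the
  constituents of $\chi_\La$ have defect $z+aw+\sum_h v_p(h)$. Here $h$ runs
  over the hook lengths of the partitions displayed on the runners
  \cite[\S\S4.3, 4.4]{GM}.
 \item By the Howlett--Lehrer comparison theorem \cite[\S3.2]{GM}, the
  Harish-Chandra restriction of $\chi_\La$ to $\GL_k(Q)\times X$ is
  $\sum\chi_{\La/\La'}\otimes\chi_{\La'}$. The sum is over the labels $\La'$
  obtained by removing $k$ nodes, and $\chi_{\La/\La'}$ is the sum of unipotent
  characters attached to the skew diagram by the Littlewood--Richardson rule. It
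  has at most $k!$ constituents, and it is trivial if all nodes come from one
  part. It contains the Steinberg character once if the diagram is a
  \emph{vertical strip}, meaning that no bead is lowered twice, and not
  otherwise.
 \item Let $T\times X$ be a Levi subgroup of a factor, where $T$ is a cyclic
  torus of order $Q^h\pm1$ (respectively $|(\eps q)^h-1|$ in type $A$) divisible
  by $p$. By Asai's formula \cite[\S4.6]{GM}, Lusztig induction from $T\times X$
  adds an $h$-hook or $h$-cohook along a runner. So it sends a unipotent
  character to a combination, with coefficients of absolute value at most 2, of
  characters of larger weight and with the same core up to $\op$.
 \item Let $e_0$ be the order of $q$ modulo $p$. The characters with given cores
  form one $e_0$-Harish-Chandra series, above a Levi subgroup $\bK_s$ of $\bC$
  of type $T^w\times X$, where $T$ is a torus as in (F4) with $h=e$ and $X$
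  carries the cores. The only exception is that in a factor of weight zero, the
  two characters with label $\La=\La^\op$ lie in different series
  \cite[\S3]{BMM}.
 \item If $\bK$ is an $e_0$-split Levi subgroup of $\bG$ and $\zeta\in\cE(K,s)$,
  then all constituents of $R_K^G(\zeta)$ lie in one block, and this block has a
  defect group containing $Z(K)_p$ (\cite[Thm.~2.5]{CE99} with
  \cite[Prop.~13.19]{CE04}).
\end{enumerate}

\begin{lem}   \label{lem:blocks}
 Let $b$ be a block in $\cE_p(G,s)$.
 \begin{enumerate}[\rm(a)]
  \item The characters in $\Irr(b)\cap\cE(G,s)$ all have the same cores up to
   $\op$, and hence the same weight $w$. For every label $\La$ with these cores,
   $b$ contains a constituent of $\chi_\La$.
  \item We have $w\le r(b)\le2pw+5$, and $w\le2p^{2\bar d_\chi+1}$ for all
   $\chi\in\Irr(b)$.
  \item If the characters in $\Irr(b)\cap\cE(G,s)$ have bounded length, then
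   $\mu(b)$ is bounded.
 \end{enumerate}
\end{lem}

\begin{proof}
(a)~~Let $\chi\in\cE(G,st)$, where $t\in C$ is a $p$-element. As $p$ is odd,
$C_{\bG^*}(t)$ is a Levi subgroup. Let $\bL$ be dual to it. Then
$\chi=\pm R_L^G(\hat t\psi)$, where $\psi\in\cE(L,s)$ and $\hat t$ is a linear
character of $p$-power order. So $\chi^0=\pm R_L^G(\psi)^0$ (see \cite{GH}).

We compute $R_L^G(\psi)$ in $C$, by (F1). The group $C_C(t)$ is of type
$Y\times X$. Here $X$ consists of factors of the same kind as those of $C$, and
$Y$ is a product of linear and unitary groups. The maximal tori of $Y$ are
products of cyclic tori as in (F4). A unipotent character of $Y$ is, up to sign,
an average $|W_Y|^{-1}\sum_y\rho(y)R_{T_y}^Y(1)$ with $\rho\in\Irr(W_Y)$, and
$|W_Y|^{-1}\sum_y|\rho(y)|\le1$. By transitivity and (F4), all constituents of
$R_L^G(\psi)$ have the same cores up to $\op$. If $w$ is their weight, then (F4)
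is applied at most $w$ times, and at most $4(2p)^w$ characters can arise at each
stage. Thus
\begin{equation}   \label{eq:basic}
 \chi^0=\sum_{\chi'\in\cE(G,s)}a_{\chi'}\,\chi'^{\,0}\qquad\text{with}\quad
 \sum|a_{\chi'}|\le\bigl(8(2p)^w\bigr)^w,
\end{equation}
and only one choice of cores, up to $\op$, occurs on the right.

This partitions $\cE_p(G,s)$ according to cores, in such a way that the matrix
$\mathsf D$ of decomposition numbers with respect to the basic set is block
diagonal. Then so is
$([\chi,\psi]^0)=\mathsf D(\mathsf D^t\mathsf D)^{-1}\mathsf D^t$. By
\cite[Thm.~3.19]{N} each part is a union of blocks. This is the first assertion.

Take a character in $\Irr(b)\cap\cE(G,s)$, and let $\bK_s$ be as in (F5). Let
$\bS$ be the Sylow $e_0$-torus of $Z^\circ(\bK_s)$, and let $\bK$ be dual to
$\bK^*=C_{\bG^*}(\bS)$. Then $C_{\bK^*}(s)=\bK_s$. By (F1) and (F6), the whole
$e_0$-Harish-Chandra series of our character lies in $b$. By (F5) this gives the
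second assertion.
\smallskip

(b)~~By (F6) a defect group $D$ of $b$ contains $Z=Z(K)_p$. The torus $Z(\bK)$
has the same order polynomial as $Z^\circ(\bK^*)$, and
$\bS\le Z^\circ(\bK^*)\le Z^\circ(\bK_s)$. So the rank of $Z$ lies between $w$
and $\dim Z^\circ(\bK_s)\le2ew+5$. Since $p\nmid4e$, the group $S$ contains the
Sylow $p$-subgroup of $Z^\circ(\bK_s)^F$, and so $|Z|\ge p^{z+aw}$.

A basic set of $b$ contains a character of height zero. By (a) and (F2) we get
$|D|=p^{z+aw}\prod_j(w_j!)_p$. Hence $|D:Z|\le p^w$, and
$w\le r(b)\le2ew+5+w\le2pw+5$.

In each factor, place the whole weight on one fixed runner, in the shape of a
character of $\fS_{w_j}$ of $p'$-degree. By (a) and (F2) this gives distinct
characters of height zero in $b$. They are trivial on $Z(G)_p$, as $s$ is a
$p'$-element. So $w_j<p^{2\bar d_\chi+1}$, by (\ref{eq:mac}) and
Lemma~\ref{lem:count}(b).
\smallskip

(c)~~We have $l(b)\le4(2p)^w$ and $w\le r(b)$. Now use (\ref{eq:basic}).
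\end{proof}

\begin{prop}   \label{prop:linear}
 In the linear case, $\mu(b)$ is bounded.
\end{prop}

\begin{proof}
Let $\ka$ denote the cores of $b$. Set $k_j=ew_j/2$ if $G$ is unitary, and
$k_j=ew_j$ otherwise. Then $|\GL_{k_j}(Q)|_p=p^{aw_j}(w_j!)_p$. Let
$n'=n-\delta\sum k_j$. If $n'<2$, then $n\le2pw+1$ and Theorem~\ref{thm:rank}
applies. Otherwise, using (\ref{eq:levi}) in each factor, we obtain a split Levi
subgroup $M=A\times G_{n'}$ with $s=(\sigma,s')$. Here $A$ is a product of at
most two general linear groups of degree at most $2pw$.

By the hook formula the constituents of $\chi_\ka$, viewed in
$\cE(G_{n'},s')$, lie in blocks with central defect group. Each of these blocks
contains only one member of the basic set. Let $f'$ be the sum of their
idempotents, and let $f_\sigma$ be the idempotent of $\cE_p(A,\sigma)$. Let $f_U$
be the averaging idempotent of the unipotent radical of a parabolic subgroup
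with Levi complement $M$. Then $f=f_Uf_\sigma f'$ is an idempotent commuting with
$M$. By (F1) and (F3),
$$(\chi_\La)_f=\sum_{\La'}\chi_{\La/\La'}\otimes\chi_\ka ,$$
where $\La'$ runs over the labels contained in $\La$ that are equal to $\ka$ or
$\ka^\op$ in each factor.

Let $\La$ be obtained from $\ka$ by moving, in each factor, a bead in the highest
occupied position $w_j$ steps up its runner. This adds $k_j$ nodes to the first
part of one partition. Then only $\La'=\ka$ occurs. Indeed, suppose that
$\ka^\op$ is contained in $\La$ for a symbol $\ka$ with partitions
$(\alpha,\beta)$, the first of which was enlarged. Lowering beads preserves the
defect of a symbol, so $\ka$ has defect zero, and $\beta_1\le\alpha_1$ by our
choice of bead. From
$\alpha\subseteq\beta\subseteq(\alpha_1+k_j,\alpha_2,\ldots)$ we get
$\alpha=\beta$, that is, $\ka^\op=\ka$.

Let $\chi$ be a constituent of $\chi_\La$ in $b$. In a factor of positive weight
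$\La$ labels a single character, and the other factors are left untouched.
Hence $\chi_f=\xi\otimes\psi$, where $\xi\in\cE(A,\sigma)$ corresponds to the
trivial character and $\psi$ is a sum of 1, 2 or 4 constituents of $\chi_\ka$.
By (F2), $|G|/\chi(1)$ and $|M|/\chi_f(1)$ both have $p$-part
$p^{z+aw}\prod_j(w_j!)_p$. So Lemma~\ref{lem:full} applies.

For $\chi'\in\Irr(b)\cap\cE(G,s)$, the character $\chi'_f$ has at most
$\prod_j(4\cdot k_j!)$ constituents. Each has bounded length, by
Theorem~\ref{thm:rank} applied to the factors of $A$. We conclude by
Lemma~\ref{lem:blocks}(c).
\end{proof}

In the unitary case we shrink the core step by step. Fix a factor. It has $N$
runners, where $N=e\ge3$ for partitions and $N=2e$ for symbols. For
$j,y\in\ZZ$, let $(j,y)$ denote the position $2j+ey$ in the first case, and the
position $j+ey$ in row $y\bmod2$ in the second. We say that it lies on runner
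$j$ at \emph{level} $y$. Then $(j+N,y)=(j,y+2)$, and lowering a bead moves it
from $(j+1,y)$ to $(j,y)$. We call this a \emph{$j$-move}, with $j$ taken modulo
$N$. For symbols, $\op$ sends $(j,y)$ to $(j+e,y-1)$.

A core $\ka$ has beads at the positions $(j,y)$ with $y<a_j$, for integers $a_j$
such that $a_{j+N}=a_j-2$. Set $k_j=a_{j+1}-a_j$ and $k_j^+=\max\{k_j,0\}$.
Suppose that $k_i>0$. Let $J=\{i\}$ for partitions and $J=\{i,i+e\}$ for symbols,
and set $k=\sum_{j\in J}k_j^+$. Let $\ka'$ be the core obtained by exchanging the
runners $j$ and $j+1$ for all $j\in J$ with $k_j>0$. This removes $k$ nodes.
(If $e=1$, then $k_{i+1}=-2-k_i$ is negative.)

For a label $\La$ with core $\ka$ and weight $w$, let $\Omega(\La)$ be the set of
labels with core $\ka'$ or $\ka'^{\,\op}$ that arise from $\La$ by removing a
vertical strip of size $k$. They all have weight $w$.

\begin{lem}   \label{lem:abacus}
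 In this situation the following hold.
 \begin{enumerate}[\rm(a)]
  \item If every positive $k_j$ with $j\in J$ exceeds $4w$, then
   $|\Omega(\La)|\le1$.
  \item If $\La$ is obtained from $\ka$ by moving the top bead of runner $i+1$
   up $w$ steps, then $\Omega(\La)=\{\La'\}$, where $\La'$ is obtained from
   $\ka'$ by moving the top bead of runner $i$ up $w$ steps.
 \end{enumerate}
\end{lem}

\begin{proof}
Let $n_j$ be the number of levels at which $\La$ has a bead on runner $j+1$ and a
gap on runner $j$. Let $n_j'$ count the opposite pattern, so that
$n_j-n_j'=k_j$. We claim that
\begin{equation}   \label{eq:nj}
 n_j\le k_j^++w,\qquad\text{and}\qquad n_j=k_j^+\ \text{ if }|k_j|\ge w.
\end{equation}
By symmetry assume that $k_j\ge0$. A level $y$ counted by $n_j'$ shows either a
bead on runner $j$ with $y\ge a_j$, or a gap on runner $j+1$ with $y<a_{j+1}$.
So $n'_j\le w$. If there is such a level, then the two runners carry weight at
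least $(y-a_j+1)+(a_{j+1}-y)=k_j+1$. This proves (\ref{eq:nj}).

Let $\La'\in\Omega(\La)$, and let $u_j$ be the number of $j$-moves leading to it.
The core of $\La'$ has parameters $a_j+u_j-u_{j-1}$. Together with
$\sum u_j=k$, these determine the $u_j$. So if the core is $\ka'$, then
$u_j=k_j^+$ for $j\in J$, and $u_j=0$ otherwise. For symbols, the sums
$a_j+a_{j+e}$ are unchanged by $\op$, and they determine the sums $u_j+u_{j+e}$
in the same way. So in all cases $u_j=0$ for $j\notin J$.
\smallskip

Assume first that $e\ge2$. Then no two elements of $J$ are consecutive. So each
lowered bead lies directly above a gap in its row, and $u_j\le n_j$. In (b) we
have $n_j=k_j^+$ for $j\in J$. Hence all these beads must be lowered, and doing
so gives the stated label.

In (a) the same argument applies by (\ref{eq:nj}), unless we have a symbol with
$k_{i+e}\le0$ and $x=u_{i+e}>0$. In that event $\La'$ has core $\ka'^{\,\op}$,
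and (\ref{eq:nj}) gives $x\le w$ and $|k_{i+e}|<w$. Comparing the differences
$a_{i+1}-a_i$ of the two cores, we find $k-2(k-x)=k_{i+e}$. So $k_i=k<3w$,
contrary to the assumption.
\smallskip

Now let $e=1$. Then $N=2$ and $k=k_i$. Let $x=u_{i+1}$ be the number of lowered
beads on runner $i$. If $x=0$ we conclude as before. So suppose that $x>0$. A
lowered bead at $(i,y)$ has a gap somewhere below it in its row, and this gap
lies on runner $i$ or $i+1$ at a level less than $y$.

In (b) this is impossible: the beads on runner $i$ have level less than $a_i$,
and the gaps on both runners have level at least $a_i$. In (a) it gives
$a_i-w<y<a_i+w$, so $x<2w$. As $x>0$, the core of $\La'$ is $\ka'^{\,\op}$.
Comparing differences we find $-k+4x=k-2$. So $k=2x+1<4w$, contrary to the
assumption.
\end{proof}

\begin{prop}   \label{prop:unitary}
 In the unitary case, $\mu(b)$ is bounded.
\end{prop}

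\begin{proof}
Consider one step $\ka\mapsto\ka'$ in one factor, leaving the other factor, if
any, unchanged. The $k$ removed nodes are addable to $\ka'$, so the ranks
satisfy $\rk\ka\le2\rk\ka'+4$. We only make a step when $\rk\ka\ge14$. Then
$\rk\ka'\ge5$, so (\ref{eq:levi}) is available and $s'$ is again isolated.

Let $f_U$ and $f_\sigma$ be as in the proof of Proposition~\ref{prop:linear}. Let
$f_\gamma\in\cO A$ be the idempotent of a non-degenerate linear character
$\gamma$ of a maximal unipotent subgroup of $A$. It has rank one on the member
of $\cE(A,\sigma)$ that corresponds to the Steinberg character, and it
annihilates the others. Let $f'$ be the sum of the block idempotents in
$\cE_p(G_{n-\delta k},s')$ with the new cores. Then $f=f_Uf_\sigma f_\gamma f'$
is an idempotent commuting with $G_{n-\delta k}$. (It acts as an analogue of the
Bernstein--Zelevinsky derivative.) By (F1), (F3) and Lemma~\ref{lem:blocks}(a),
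$$(\chi_\La)_f=\sum_{\La'\in\Omega(\La)}\chi_{\La'}$$
as characters of $G_{n-\delta k}$.

For $\La$ as in Lemma~\ref{lem:abacus}(b), the right hand side is a single
$\chi_{\La'}$. By (F2) its constituents have the same defect as those of
$\chi_\La$. The 1, 2 or 4 constituents $\chi$ of $\chi_\La$ all have the same
value $\chi(f)$. Indeed, they are permuted by graph automorphisms of the factors
of type $D$, and these preserve the Levi subgroup $\GL_k(Q)\times X$ and the set
of its unipotent characters selected by $f$. By Lemma~\ref{lem:blocks}(a), every
block with the old cores contains one such $\chi$. Since $p$ is odd,
Lemma~\ref{lem:full} applies to all these blocks. Therefore
$$\len(\chi_\La)\le\sum_{\La'\in\Omega(\La)}\len(\chi_{\La'})$$
for every label $\La$ with the old cores.

Let $\lambda(\ka)$ be the largest length of such a $\chi_\La$. We have shown that
$\lambda(\ka)\le2(2p)^w\lambda(\ka')$. By Lemma~\ref{lem:abacus}(a), even
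$\lambda(\ka)\le\lambda(\ka')$, unless $0<k_j\le4w$ for some $j\in J$. We must
count the steps of this last kind.

An \emph{inversion} of $\ka$ is a pair $j<j'$ with $a_j<a_{j'}$, taken up to
simultaneous translation by $N$. Its \emph{size} is $a_{j'}-a_j$. Since
$a_{j+N}=a_j-2$, there are finitely many inversions, and at most $N^2$ of each
size. Exchanging runners $j$ and $j+1$ with $k_j>0$ destroys one inversion, of
size $k_j$. It creates none, and keeps the sizes of the others. So the process
terminates, and in each factor at most $4wN^2$ steps can increase the bound. The
total loss is bounded.

When we stop, either $\rk\ka<14$, or $a_0\ge a_1\ge\cdots\ge a_N=a_0-2$. In the
second case all positions below some interval of length $4e$ are beads and all
positions above it are gaps, so $\rk\ka=O(p^2)$. After treating both factors we
have therefore reached a group of rank $O(p^2+pw)$. There all lengths are bounded
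by Theorem~\ref{thm:rank}. We conclude by Lemma~\ref{lem:blocks}(c).
\end{proof}

\subsection{Non-defining characteristic: the general case}

We return to the simply connected groups $H$, and allow $p=2$ again. Groups of
classical type are understood to exclude the triality and Suzuki groups.

\begin{prop}   \label{prop:isolated}
 Let $H$ be of classical type and of rank $n$. The blocks $b$ in $\cE_p(H,s)$,
 for isolated $p'$-elements $s$, are good. If $p$ divides $|Z(H)|$, then such a
 block is principal and $n\le2r(b)$.
\end{prop}

\begin{proof}
Suppose first that $p=2$, or that $H=\SL_{n+1}(\eps q)$ with $p\mid q-\eps$. This
covers all cases in which $p$ divides $|Z(H)|$. Isolated elements of $H^*$ are
trivial in type $A$, and are 2-elements otherwise. So $s=1$, and $b$ is the
principal block (see \cite[Ch.~21]{CE04}). For odd $p$, the diagonal matrices
show that $r(b)\ge n$. For $p=2$, the involutions in a maximally split torus show
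that $r(b)\ge n/2$. So (a) follows from Theorem~\ref{thm:rank}.

Let $e_0$ be the order of $q$ modulo $p$, or modulo 4 if $p=2$. The relative Weyl
group of a Sylow $e_0$-torus is of type $A$, $B$ or $D$, and has a quotient
$\fS_m$ with $m\ge n/2$. Its characters of $p'$-degree parametrise distinct
unipotent characters of $H$ of $p'$-degree \cite[\S6]{Ma}. These have height zero
in $b$ and are trivial on $Z(H)$. By (\ref{eq:mac}) and
Lemma~\ref{lem:count}(b), $n\le2p^{2\bar d_\theta+1}$ for all
$\theta\in\Irr(b)$. Since $r(b)\le3n$, this gives (b).

In all other cases $\bH$ is the derived subgroup of a group $\bG$ as in
\S\ref{ssec:iso}, and $|G:HZ(G)|$ is prime to $p$. The block $b$ is covered by a
block $B$ of the kind treated there, with $r(b)\le r(B)\le r(b)+3$. If
$\chi\in\Irr(B)$ lies over $\theta$, then $\bar d_\chi=\bar d_\theta$. So (b)
follows from Lemma~\ref{lem:blocks}(b). Part (a) follows from
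Propositions~\ref{prop:linear} and~\ref{prop:unitary} and
Lemma~\ref{lem:normal}(c).
\end{proof}

\begin{prop}   \label{prop:cross}
 The blocks of the groups $H$ in non-defining characteristic are good.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:rank} we may assume that $\bH$ has rank $n>8$, so that it is
of classical type. Let $G=H$ in type $A$, and otherwise let $G=G_n$ be as in
\S\ref{ssec:iso}. Then $|G:HZ(G)|\le4$. Let $B$ be a block of $G$ covering the
given block $b$, so that $r(b)\le r(B)\le r(b)+3$. If $\chi\in\Irr(B)$ lies over
$\theta\in\Irr(b)$, then $\bar d_\chi\le\bar d_\theta+2$. By
Lemma~\ref{lem:normal}(c) it is enough to prove that the blocks $B$ are good.

Let $B$ lie in $\cE_p(G,s)$. The component group of $C_{\bG^*}(s)$ is cyclic of
$p'$-order. Let $\bL$ be dual to the smallest Levi subgroup containing
$C_{\bG^*}^\circ(s)$. By Bonnaf\'e--Dat--Rouquier \cite[Thms.~1.1 and~7.7]{BDR},
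there is a group containing $L$ as a normal subgroup of $p'$-index, and a block
of it that is Morita equivalent to $B$ over $\cO$, has isomorphic defect groups,
and covers a block $B_L$ in $\cE_p(L,s)$.

We have $[\bL,\bL]^F=H_1\times\cdots\times H_t$, with $H_i$ simply connected of
classical type. Since $s$ is isolated in $\bL^*$,
Proposition~\ref{prop:isolated} applies to blocks $b_i$ of $H_i$ under $B_L$. The
quotient
$$X=L/Z(L)H_1\cdots H_t$$
embeds into $H^1(F,Z([\bL,\bL]))$. This is a product of abelian groups of orders
$|Z(H_i)|$, each generated by two elements.

Let $r\ge\max\{1,r(B)\}$. At most $r$ of the $b_i$ have positive defect, so
$\prod_i\mu(b_i)$ is bounded. If $p$ divides $|Z(H_i)|$, then $b_i$ has positive
defect and $H_i$ has rank at most $2r$, so that $|Z(H_i)|\le2r+1$. Hence
$|X|_p\le(2r+1)^r$. By Lemma~\ref{lem:normal}(c) and (b), $\mu(B_L)$ and
$\mu(B)$ are bounded. This is (a).

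Let $\chi\in\Irr(B)$ and $d=\bar d_\chi$. There is $\psi\in\Irr(B_L)$ with the
same defect as $\chi$, so
$$|Z(L):Z(G)|_p\cdot p^{\bar d_\psi}=p^d .$$
In particular $Z(L)_p$ has rank at most $d+3$. If
$\theta_1\otimes\cdots\otimes\theta_t$ lies under $\psi$, with
$\theta_i\in\Irr(b_i)$, then $\sum_i\bar d_{\theta_i}\le d$.

Suppose that $\bar d_{\theta_i}=0$. Then $b_i$ has a central defect group. If $p$
divided $|Z(H_i)|$, then $b_i$ would be principal and $H_i$ would have a
non-trivial central Sylow $p$-subgroup, which is not the case. So
$p\nmid|Z(H_i)|$ and $b_i$ has defect zero. Thus at most $d$ indices $i$
contribute to the defect group or to $X_p$, and
$$r(B)=r(B_L)\le\sum_ir(b_i)+(d+3)+2d\le p^{O(d+1)}.$$
This is (b).
\end{proof}

Theorem~C now follows from the remarks at the start of Section~\ref{sec:sym} and
Propositions~\ref{prop:sym}, \ref{prop:defchar} and~\ref{prop:cross}. With it,
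the proofs of Theorems~A and~B are complete.

\begin{thebibliography}{99}

\bibitem{BDR}
C.~Bonnaf\'e, J.-F.~Dat and R.~Rouquier, Derived categories and Deligne--Lusztig
varieties II. \emph{Ann. of Math.} {\bf185} (2017), 609--670.

\bibitem{BR03}
C.~Bonnaf\'e and R.~Rouquier, Cat\'egories d\'eriv\'ees et vari\'et\'es de
Deligne--Lusztig. \emph{Publ. Math. IH\'ES} {\bf97} (2003), 1--59.

\bibitem{BR09}
C.~Bonnaf\'e and R.~Rouquier, Compactification des vari\'et\'es de
Deligne--Lusztig. \emph{Ann. Inst. Fourier} {\bf59} (2009), 621--640.

\bibitem{Br41}
R.~Brauer, Investigations on group characters. \emph{Ann. of Math.} {\bf42}
(1941), 936--958.

\bibitem{Br63}
R.~Brauer, Representations of finite groups. In: \emph{Lectures on Modern
Mathematics I}, Wiley, 1963, 133--175.

\bibitem{BMM}
M.~Brou\'e, G.~Malle and J.~Michel, Generic blocks of finite reductive groups.
\emph{Ast\'erisque} {\bf212} (1993), 7--92.

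\bibitem{Ca}
M.~Cabanes, Local structure of the $p$-blocks of $\tilde S_n$. \emph{Math. Z.}
{\bf198} (1988), 519--543.

\bibitem{CE99}
M.~Cabanes and M.~Enguehard, On blocks of finite reductive groups and twisted
induction. \emph{Adv. Math.} {\bf145} (1999), 189--229.

\bibitem{CE04}
M.~Cabanes and M.~Enguehard, \emph{Representation Theory of Finite Reductive
Groups}. Cambridge University Press, 2004.

\bibitem{Da}
E.~C.~Dade, Block extensions. \emph{Illinois J. Math.} {\bf17} (1973), 198--272.

\bibitem{DL}
P.~Deligne and G.~Lusztig, Representations of reductive groups over finite
fields. \emph{Ann. of Math.} {\bf103} (1976), 103--161.

\bibitem{Du}
O.~Dudas, A note on decomposition numbers for groups of Lie type of small rank.
\emph{J. Algebra} {\bf388} (2013), 364--373.

\bibitem{Due}
O.~D\"uvel, On Donovan's conjecture. \emph{J. Algebra} {\bf272} (2004), 1--26.

\bibitem{Et}
A.~Eteve, Tilting representations of finite groups of Lie type.
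arXiv:2412.13326.

\bibitem{FS}
P.~Fong and B.~Srinivasan, The blocks of finite classical groups. \emph{J. reine
angew. Math.} {\bf396} (1989), 122--191.

\bibitem{GH}
M.~Geck and G.~Hiss, Basic sets of Brauer characters of finite groups of Lie
type. \emph{J. reine angew. Math.} {\bf418} (1991), 173--188.

\bibitem{GM}
M.~Geck and G.~Malle, \emph{The Character Theory of Finite Groups of Lie Type:
A Guided Tour}. Cambridge University Press, 2020.

\bibitem{GrH}
J.~Gruber and G.~Hiss, Decomposition numbers of finite classical groups for
linear primes. \emph{J. reine angew. Math.} {\bf485} (1997), 55--91.

\bibitem{HK}
G.~Hiss and R.~Kessar, Scopes reduction and Morita equivalence classes of blocks
in finite classical groups I, II. \emph{J. Algebra} {\bf230} (2000), 378--423;
{\bf283} (2005), 522--563.

\bibitem{HH}
P.~N.~Hoffman and J.~F.~Humphreys, \emph{Projective Representations of the
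Symmetric Groups}. Oxford University Press, 1992.

\bibitem{Hu}
J.~E.~Humphreys, Defect groups for finite groups of Lie type. \emph{Math. Z.}
{\bf119} (1971), 149--152.

\bibitem{Ke}
R.~Kessar, Blocks and source algebras for the double covers of the symmetric and
alternating groups. \emph{J. Algebra} {\bf186} (1996), 872--933.

\bibitem{Ku}
B.~K\"ulshammer, Morita equivalent blocks in Clifford theory of finite groups.
\emph{Ast\'erisque} {\bf181--182} (1990), 209--215.

\bibitem{KP}
B.~K\"ulshammer and L.~Puig, Extensions of nilpotent blocks. \emph{Invent. Math.}
{\bf102} (1990), 17--71.

\bibitem{La73}
P.~Landrock, A counterexample to a conjecture on the Cartan invariants of a group
algebra. \emph{Bull. London Math. Soc.} {\bf5} (1973), 223--224.

\bibitem{La81}
P.~Landrock, On the number of irreducible characters in a 2-block.
\emph{J. Algebra} {\bf68} (1981), 426--442.

\bibitem{Ma}
G.~Malle, Height 0 characters of finite groups of Lie type. \emph{Represent.
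Theory} {\bf11} (2007), 192--220.

\bibitem{MNS}
G.~Malle, G.~Navarro and B.~Sambale, On defects of characters and decomposition
numbers. \emph{Algebra Number Theory} {\bf11} (2017), 1357--1384. Section numbers
refer to the preprint of November 2016.

\bibitem{MR}
G.~Malle and G.~R.~Robinson, On the number of simple modules in a block of a
finite group. \emph{J. Algebra} {\bf475} (2017), 423--438.

\bibitem{MT}
G.~Malle and D.~Testerman, \emph{Linear Algebraic Groups and Finite Groups of Lie
Type}. Cambridge University Press, 2011.

\bibitem{Mu}
M.~Murai, On blocks of normal subgroups of finite groups. \emph{Osaka J. Math.}
{\bf50} (2013), 1007--1020.

\bibitem{N}
G.~Navarro, \emph{Characters and Blocks of Finite Groups}. Cambridge University
Press, 1998.

\bibitem{Ol}
J.~B.~Olsson, \emph{Combinatorics and Representations of Finite Groups}.
Universit\"at Essen, 1993.

\bibitem{OAI}
OpenAI, Donovan's conjecture over algebraically closed fields. Preprint,
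September 2026, \texttt{github.com/openai/math}.

\bibitem{Ru}
L.~Ruhstorfer, The Alperin--McKay conjecture for the prime 2. \emph{Ann. of
Math.} {\bf201} (2025), 379--457.

\bibitem{Sc}
J.~Scopes, Cartan matrices and Morita equivalence for blocks of the symmetric
groups. \emph{J. Algebra} {\bf142} (1991), 441--455.

\bibitem{Zh}
X.~Zhu, Tame categorical local Langlands correspondence. Preprint, 2025.

\end{thebibliography}

\end{document}
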